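# Global Strichartz estimates for the hydrogen atom and other slowly decaying attractive potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global-in-time Strichartz estimates without loss on the continuous spectral subspace of $-\Delta-Z|x|^{-\mu}$, for all $Z>0$, $0<\mu<2$, $n\ge2$ and all admissible pairs, including the endpoint. For $n\ge3$ we also treat large, non-radial, singular perturbations, including multi-centre Coulomb potentials of positive total charge. All admissible inhomogeneous estimates hold except the double endpoint. That estimate is false: its best constant on $[0,T]$ grows exactly like $\log T$.

## 1. Introduction

Let $H=-\Delta+V$ on $L^2(\mathbb R^n)$, defined as a form sum, and let $P_c$ be the projection onto its continuous subspace. A pair $(q,p)$ is *admissible* if
$$2\le q\le\infty,\qquad 2\le p<\infty,\qquad \frac2q+\frac np=\frac n2 .$$
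We write $L^qL^p=L^q(\mathbb R_t;L^p_x)$ and, for $n\ge3$, $2^*=\frac{2n}{n-2}$ and $2_*=\frac{2n}{n+2}$.

### Previous results

Global Strichartz estimates are known, under spectral assumptions, for potentials decaying faster than $|x|^{-2}$ [RoS] or like $|x|^{-2}$ [BPST]. With slower decay they can fail [GVV]. Mizutani [M] proved them for slowly decaying *repulsive* potentials, including $+Z|x|^{-\mu}$ for $n\ge3$.

In the attractive case, eigenvalues accumulate at zero and the spectral density does not vanish there [Y]. Weighted $L^2$ resolvent bounds down to zero energy are due to Fournais–Skibsted [FS] and Skibsted [S]. The best dispersive results are recent.

* Hoshiya and Taira [HT] proved dispersive and Strichartz estimates for negative Coulomb-like potentials in dimension one.
* For $V=-Z/|x|$ on $\mathbb R^3$, Gao, Jia and Zhang [GJZ] proved
$$\|e^{-itH}P_c\|_{L^1\to L^\infty}\lesssim |t|^{-3/2}+Z|t|^{-1},$$
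and showed that the rate $|t|^{-1}$ is sharp.

Thus the decay hypothesis of the Keel–Tao theorem [KT] is false for the hydrogen atom. To our knowledge, no global admissible estimate for general $L^2$ data, apart from the trivial pair $(\infty,2)$, was known for $-Z|x|^{-\mu}$ in any dimension $n\ge2$.

### New results

Fix $0<\mu<2$. We consider $V=-Q(|x|)+W(x)$ in two classes.

**(A)** $n\ge2$, $Q(r)=Zr^{-\mu}$ with $Z>0$, and $W=0$.

**(B)** $n\ge3$, the function $Q(|x|)$ is smooth on $\mathbb R^n$, and for some $c,\kappa>0$,
$$Q\ge c\langle r\rangle^{-\mu},\qquad |\partial_x^\gamma Q|\le C_\gamma\langle x\rangle^{-\mu-|\gamma|},\qquad 0\le -rQ'\le(2-2\kappa)Q .$$
The function $W$ is real and measurable, and for some $\epsilon>0$ and finitely many points $x_m$,
$$|W(x)|\le C\langle x\rangle^{-1-\mu/2-\epsilon}\Big(1+\sum_m|x-x_m|^{-1}\Big).$$

Class (B) contains $V=-\sum_m Z_m|x-x_m|^{-1}$ whenever $Z=\sum Z_m>0$: take $Q=Z\langle r\rangle^{-1}$. There is no smallness or non-resonance hypothesis.

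**Theorem 1.** *Assume (A) or (B). For every admissible $(q,p)$,*
$$\|e^{-itH}P_cf\|_{L^qL^p}\le C\|f\|_{L^2}.\tag{1.1}$$
*If $(\tilde q,\tilde p)$ is also admissible and $(q,\tilde q)\ne(2,2)$, then*
$$\Big\|\int_0^te^{-i(t-t')H}P_cF(t')\,dt'\Big\|_{L^qL^p}\le C\|F\|_{L^{\tilde q'}L^{\tilde p'}}.\tag{1.2}$$

**Theorem 2.** *Assume (A) or (B), with $n\ge3$. Let $C(T)$ be the norm of the operator in (1.2) from $L^2([0,T];L^{2_*})$ to $L^2([0,T];L^{2^*})$. Then $C(T)$ is comparable to $\log T$ for large $T$. In particular, the global double-endpoint estimate is false.*

These theorems decide every admissible estimate for the two classes. Theorem 2 contrasts with the repulsive case, where the double endpoint holds [M]. We do not treat a non-radial leading term $Q$.

### Method

We use the idea of Hassell and Zhang [HZ]. They write the solution as an integral over energies, split it in phase space, and apply $TT^*$ to each piece separately, so that conjugate points never appear. Our pieces are the almost radially outgoing waves, the almost radially incoming waves, and the rest. Related decompositions appear in [BT, M].

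In $TT^*$ for an outgoing or incoming piece, the phase is strictly concave in energy and angular momentum. Our kernel bound is still worse than the free one by an unbounded factor, because a particle slows down as it escapes. We therefore do not apply the Keel–Tao theorem globally. Instead we interpolate the kernel bound with a space-time $L^2$ bound. This gives exponential almost orthogonality between dyadic spatial shells, even at the endpoint. The remaining piece is summed over shells by a virial estimate.

We assume $n\ge3$ until Section 7.

## 2. An estimate at unit energy

In Sections 2–4, $Q\ge0$ is any smooth function on $(0,\infty)$ that tends to $0$ at infinity and satisfies, for some $0<\kappa\le1$,
$$0\le-rQ'\le(2-2\kappa)Q,\qquad |(r\partial_r)^aQ|\le C_aQ\quad(a\ge1).\tag{2.1}$$
This holds in both (A) and (B). It is preserved, with the same constants, under $Q\mapsto\lambda^{-2}Q(\cdot/\lambda)$. Implicit constants in these sections depend on $Q$ only through $\kappa$ and the $C_a$.

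Put $k=(1+Q)^{1/2}$ and $\rho=rk$. Then
$$k\ge1\text{ is nonincreasing},\qquad \kappa\le r\partial_r\rho/\rho\le1.\tag{2.2}$$
For $j\in\mathbb Z$ let
$$R_j=2^j,\qquad k_j=k(R_j),\qquad \rho_j=\rho(R_j),\qquad T_j=\frac{R_j^2}{1+\rho_j},$$
$$A_j=\{R_j\le|x|<2R_j\},\qquad \tilde A_j=\{R_j/2<|x|<4R_j\}.$$
On $\tilde A_j$ we have $\rho_j/2\le\rho\le4\rho_j$ and $k\sim k_j$. If $\rho_j\ge1$, then $T_j\sim R_j/k_j$, the time needed to cross the shell.

Write $\mathcal L=i\partial_t+\Delta+Q$ and $u(t)=(2\pi)^{-1/2}\int e^{-itE}\hat u(E)\,dE$. Define
$$\|F\|_Y=\sum_jT_j^{1/2}\|F\|_{L^2(\mathbb R\times A_j)},$$
$$\mathcal N(u)^2=\liminf_{R\to\infty}\frac1R\int_{\mathbb R}\int_{R<|x|<2R}\big(|u|^2+|\nabla u|^2\big)\,dx\,dt .$$

**Proposition 3.** *Suppose that $u\in L^2(\mathbb R;H^1(B))$ for every ball $B$, that $\hat u$ is supported in $1\le E\le2$, and that $\mathcal Lu=F$ for $x\ne0$. Then*
$$\|u\|_{L^2L^{2^*}}\le\Big(\sum_j\|u\|_{L^2L^{2^*}(A_j)}^2\Big)^{1/2}\lesssim \mathcal N(u)+\|F\|_Y .$$

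The first inequality is just $\ell^2\subset\ell^{2^*}$. The second is proved in Section 4.

### A single shell

We use Fujiwara's theorem [F]: if $\tilde V$ is real and smooth, with $|\partial^\gamma\tilde V|\le C_\gamma$ for $|\gamma|\ge2$, then
$$\|e^{-it(-\Delta+\tilde V)}\|_{L^1\to L^\infty}\le C|t|^{-n/2}\qquad(0<|t|\le t_0),$$
where $C$ and $t_0$ depend only on $n$ and the $C_\gamma$. By [KT], Strichartz estimates then hold on unit time intervals. The next argument follows [ST, BGT].

**Lemma 4.** *Let $u\in L^2(\mathbb R;H^1(\tilde A_j))$, with $\hat u$ supported in $|E|\le4$. For admissible $(q,p)$,*
$$\|u\|_{L^qL^p(A_j)}\lesssim T_j^{-1/2}\|u\|_{L^2(\mathbb R\times\tilde A_j)}+T_j^{1/2}\|\mathcal Lu\|_{L^2(\mathbb R\times\tilde A_j)} .$$

*Proof.* Call the right side $X$. Take cutoffs $\chi,\chi_1\in C_c^\infty(\tilde A_j)$ at scale $R_j$, with $\chi=1$ on $A_j$ and $\chi_1=1$ on $\operatorname{supp}\chi$. Pair $\mathcal Lu$ with $\chi_1^2u$ and use $\|\partial_tu\|\le4\|u\|$. In space-time $L^2$ norms this gives
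$$\|\chi_1\nabla u\|^2\lesssim(k_j^2+R_j^{-2})\|u\|^2+\|u\|\|\mathcal Lu\|\lesssim(1+\rho_j)X^2 .$$
Since $T_jR_j^{-2}=(1+\rho_j)^{-1}$, it follows that $T_j^{1/2}\|\mathcal L(\chi u)\|\lesssim X$.

The potential $\tilde V(x)=-T_j(\chi_1Q)(T_j^{1/2}x)$ satisfies
$$|\partial^\gamma\tilde V|\lesssim\rho_j^2(1+\rho_j)^{-1-|\gamma|/2}\le1\qquad(|\gamma|\ge2).$$
By scaling, $-\Delta-\chi_1Q$ obeys uniform Strichartz estimates on intervals $I$ of length $T_j$. Duhamel's formula gives
$$\|\chi u\|_{L^q(I;L^p)}\lesssim\inf_{t\in I}\|\chi u(t)\|_2+\|\mathcal L(\chi u)\|_{L^1(I;L^2)}.$$
The right side is at most $T_j^{-1/2}\|\chi u\|_{L^2(I;L^2)}+T_j^{1/2}\|\mathcal L(\chi u)\|_{L^2(I;L^2)}$. Sum the squares over a partition of $\mathbb R$ into such intervals, and use $q\ge2$. ∎

### Separation of variables

Let $\Lambda=(-\Delta_{S^{n-1}}+(n-2)^2/4)^{1/2}$. Its eigenvalues are $\nu\in\frac{n-2}2+\mathbb N_0$, so $\nu\ge\frac12$. Let $\mathcal H=L^2(\mathbb R_E\times S^{n-1})$, and set
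$$s=\log r,\qquad v=r^{(n-2)/2}\hat u,\qquad G=r^{(n+2)/2}\hat F,\qquad \Theta=r^2(E+Q).$$
With primes denoting $s$-derivatives, $\mathcal Lu=F$ becomes
$$v''+(\Theta-\Lambda^2)v=G.\tag{2.3}$$
Integrating over the $s$-interval corresponding to $\tilde A_j$, we have
$$\begin{aligned}T_j^{-1}\|u\|^2_{L^2(\mathbb R\times\tilde A_j)}&\sim\int(1+\rho)\|v\|_{\mathcal H}^2\,ds,\\ T_j\|F\|^2_{L^2(\mathbb R\times\tilde A_j)}&\sim\int(1+\rho)^{-1}\|G\|_{\mathcal H}^2\,ds.\end{aligned}\tag{2.4}$$

Define $s_\nu$ by $\rho(e^{s_\nu})=4\nu$. For $\frac14\le E\le4$ and $s\ge s_\nu$, put
$$\Pi=(\Theta-\nu^2)^{1/2},\qquad e_\pm(s,E,\nu)=\Pi^{-1/2}\exp\Big(\pm i\int_{s_\nu}^s\Pi\Big).$$
In this region $\Pi\sim\rho$, and $|\Pi'|+|\Pi''|\lesssim\Pi$ by (2.1). Direct calculation gives
$$e_\pm''+\Pi^2e_\pm=\varpi e_\pm,\qquad \varpi=\Pi^{1/2}(\Pi^{-1/2})''=O(1),\tag{2.5}$$
$$|e_\pm|\sim\rho^{-1/2},\qquad|e_\pm'|\lesssim\rho^{1/2},\qquad e_+'e_--e_+e_-'=2i.\tag{2.6}$$

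## 3. The outgoing and incoming pieces

Fix $\phi\in C_c^\infty((\frac14,4))$ equal to $1$ on $[1,2]$, and $\psi\in C_c^\infty((-4,4))$ equal to $1$ on $[-1,1]$, both with values in $[0,1]$. A constant $0<\delta\le\frac1{16}$ will be chosen in (3.5). Put
$$\psi_j(\nu)=\psi\big(\nu^2/(\delta\rho_j)^2\big)\ \text{ if }\rho_j\ge4,\qquad \psi_j=0\ \text{ otherwise}.$$
For $\nu\ge\frac12$ we have, on $\tilde A_j$,
$$\psi_j(\nu)\ne0\implies\rho\ge4\nu,\qquad\qquad \psi_j(\nu)\ne1\implies\rho\le4\nu/\delta.\tag{3.1}$$
For $g\in\mathcal H$ define
$$U_j^\pm g(t,r\,\cdot)=\frac{1_{A_j}}{\sqrt{2\pi}}\,r^{-\frac{n-2}2}\int e^{-itE}\phi(E)\,e_\pm(\log r,E,\Lambda)\,\psi_j(\Lambda)\,g(E,\cdot)\,dE .$$

**Proposition 5.** $\displaystyle\sum_j\|U_j^\pm g\|_{L^2L^{2^*}}^2\lesssim\|g\|_{\mathcal H}^2$.

We first transfer multipliers from the sphere to Euclidean space. For $M\in C_c^\infty([0,\infty))$, write
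$$\mathcal F_DM(y)=\int_{\mathbb R^D}e^{iy\cdot\xi}M(|\xi|^2)\,d\xi .$$

**Lemma 6.** *There is $N=N(n)$ such that*
$$\|M(\Lambda^2)\|_{L^1\to L^\infty}\lesssim\sum_{a\le N}\|\mathcal F_{n-1}M^{(a)}\|_\infty+\|\mathcal F_1M\|_\infty+\sum_{a\le N}\sup_{|y|\ge1/2}|y|^N|\partial_y^a\mathcal F_1M(y)| .$$

*Proof.* Let $\theta$ be the distance from $\omega$ to $\omega'$ on the sphere. For $|y|\le1$, the Hadamard parametrix [Hö, §17.4] gives
$$\cos(y\Lambda)(\omega,\omega')=\sum_{a\le N_0}c_a(\omega,\omega')\int_{\mathbb R^{n-1}}e^{i\theta\xi_1}\,\partial_\zeta^a\cos(y\sqrt\zeta)\big|_{\zeta=|\xi|^2}\,d\xi+O(1)$$
as distributions. Here $N_0$ depends only on $n$, and the $c_a$ and the remainder are bounded functions.

Take an even $\chi\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$. Split $M=M_0+M_1$, where $\mathcal F_1M_0=\chi\mathcal F_1M$. Inserting the parametrix into
$$M_0(\Lambda^2)=\frac1{2\pi}\int\mathcal F_1M_0(y)\cos(y\Lambda)\,dy$$
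bounds its kernel by a constant times $\sum_{a\le N_0}\|\mathcal F_{n-1}M_0^{(a)}\|_\infty+\|\mathcal F_1M\|_\infty$.

For $N$ large, the last term in the lemma controls any prescribed Schwartz seminorm of $\nu\mapsto M_1(\nu^2)$. It therefore controls the kernel of $M_1(\Lambda^2)$, since the eigenprojections of $\Lambda$ have kernels $O(\langle\nu\rangle^{n-2})$. It also controls $\|\mathcal F_{n-1}M_1^{(a)}\|_\infty$ for $a\le N_0$, since $\nu^{-1}\partial_\nu$ is continuous on even Schwartz functions. Writing $M_0=M-M_1$ finishes the proof. ∎

**Lemma 7.** *Let $l\le j-2$ and $\rho_l\ge4$. The kernel of $U_j^\pm(U_l^\pm)^*$ satisfies*
$$|K(t,x;t',x')|\lesssim(k_l/R_j)^{\frac{n-2}2}\,h(t-t'),\qquad\|h\|_{L^1}\lesssim1,\quad\|h\|_{L^\infty}\lesssim T_j^{-1}.$$

*Proof.* We treat the sign $+$. The other sign follows by conjugation and time reversal. Put $L=\rho_l$, $\tau=t-t'$, $x=r\omega\in A_j$ and $x'=r'\omega'\in A_l$. Then $r\ge2r'$, and
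$$K=(2\pi)^{-1}(rr')^{-\frac{n-2}2}(\rho_l\rho_j)^{-1/2}M(\Lambda^2)(\omega,\omega'),\tag{3.2}$$
where
$$M(\zeta)=\int e^{i\Phi(E,\zeta)-i\tau E}B(E,\zeta)\,dE,\qquad \Phi(E,\zeta)=\int_{r'}^r\Big(E+Q(\sigma)-\frac\zeta{\sigma^2}\Big)^{1/2}d\sigma .$$
Here $B=(\rho_l\rho_j)^{1/2}\,\Pi|_r^{-1/2}\,\Pi|_{r'}^{-1/2}\,\psi_l\psi_j\phi^2$, regarded as a function of $E$ and $\zeta=\nu^2$.

Call a smooth function an *amplitude* if it is compactly supported in $(\frac14,4)\times[0,4\delta^2L^2)$ and its derivatives $\partial_E^a\partial_\zeta^b$ are $O(L^{-2b})$. Then $B$ is an amplitude. We work on the convex set
$$\Omega=(\tfrac14,4)\times\{\xi\in\mathbb R^D:|\xi|<2\delta L\},\qquad D\in\{1,n-1\},$$
and put $\Psi(E,\xi)=\Phi(E,|\xi|^2)$.

*Step 1: derivatives of the phase.* The integrand of $\Phi$ is
$$P=k\Big(\frac{E+Q}{k^2}-\frac\zeta{\rho^2}\Big)^{1/2},$$
and the bracket lies in $[\frac18,4]$. Hence
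$$|\partial_E^a\partial_\zeta^b\Phi|\lesssim I_{a,2b},\qquad|\partial_E^a\partial_\xi^\gamma\Psi|\lesssim I_{a,|\gamma|},\qquad I_{a,b}:=\int_{r'}^rk^{1-2a}\rho^{-b}\,d\sigma .$$
Set $\alpha_0=(R_j/k_j^3)^{1/2}$ and $\alpha=\max(1,\alpha_0)$. From (2.2) and $r\ge2r'$,
$$I_{1,0}\lesssim T_j,\qquad I_{2,0}\sim\alpha_0^2,\qquad I_{0,2}=\int_{r'}^r\frac{d\sigma}{\sigma\rho}\sim L^{-1}.\tag{3.3}$$
Cauchy–Schwarz gives $I_{1,1}\lesssim\alpha_0L^{-1/2}$. Since $k\ge1$ and $\rho\ge L\ge1$ on $[r',r]$, we conclude that
$$|\partial_E^a\partial_\xi^\gamma\Psi|\lesssim\alpha^aL^{-|\gamma|/2}\qquad(a+|\gamma|\ge2).\tag{3.4}$$
Also $|\nabla_\xi\Psi|\lesssim|\xi|I_{0,2}\lesssim\delta$, with constants independent of $\delta$. We fix $\delta$ small enough that
$$|\nabla_\xi\Psi|\le\tfrac14.\tag{3.5}$$

*Step 2: concavity.* For $(e,\eta)\in\mathbb R\times\mathbb R^D$,
$$-\operatorname{Hess}\Psi[(e,\eta)]=\int_{r'}^r\Big(\frac{(e-2\xi\cdot\eta/\sigma^2)^2}{4P^3}+\frac{|\eta|^2}{\sigma^2P}\Big)d\sigma .$$
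We have $P\sim k$, $|\xi|/\sigma\lesssim k$, and
$$e^2\le2(e-2\xi\cdot\eta/\sigma^2)^2+8|\xi|^2|\eta|^2/\sigma^4.$$
So the integrand is $\gtrsim e^2k^{-3}+|\eta|^2\sigma^{-2}k^{-1}$. By (3.3),
$$-\operatorname{Hess}\Psi[(e,\eta)]\gtrsim\alpha_0^2e^2+L^{-1}|\eta|^2.\tag{3.6}$$

*Step 3: the oscillatory integral.* For any amplitude $\tilde B$, let
$$\mathcal I(\tau,y)=\iint e^{i(\Psi-\tau E+y\cdot\xi)}\tilde B(E,|\xi|^2)\,dE\,d\xi .$$
In the variables $(\alpha E,L^{-1/2}\xi)$, all derivatives of the amplitude are bounded. By (3.4), so are all derivatives of order at least two of the full phase $S$. Repeated integration by parts with $(1-i\nabla S\cdot\nabla)/(1+|\nabla S|^2)$ gives, for every $N$,
$$|\mathcal I|\lesssim_N\iint_\Omega\big(1+\alpha^{-1}|\partial_E\Psi-\tau|+L^{1/2}|\nabla_\xi\Psi+y|\big)^{-N}dE\,d\xi .$$

For $N>D+1$ the last integral is $O(\alpha^{-1}L^{D/2})$. Indeed, if $\alpha_0\ge1$, use $\nabla_{E,\xi}\Psi$ as the variable of integration. By (3.6), this map is injective on $\Omega$ and has Jacobian $\gtrsim\alpha^2L^{-D}$ in absolute value. If $\alpha_0<1$, use $\nabla_\xi\Psi$ in the same way for each fixed $E$.

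By (3.3), $|\partial_E\Psi-\tau|\ge|\tau|/2$ when $|\tau|\ge CT_j$. By (3.5), $|\nabla_\xi\Psi+y|\ge|y|/2$ when $|y|\ge\frac12$. Increasing $N$, we obtain
$$|\mathcal I|\lesssim L^{D/2}h_0(\tau),\qquad h_0(\tau)=\alpha^{-1}\Big(1_{|\tau|\le CT_j}+(1+|\tau|/\alpha)^{-2}\Big),\tag{3.7}$$
with an additional factor $C_N(L^{1/2}|y|)^{-N}$ when $|y|\ge\frac12$.

*Step 4: conclusion.* By Step 1, $|\partial_E^a\partial_\zeta^{b+1}\Phi|\lesssim L^{-1-2b}$. Hence each derivative $M^{(a)}$ has the same form as $M$, with another amplitude. Each $y$-derivative of $\mathcal F_1M$ costs a factor $L$, which the additional decay absorbs when $|y|\ge\frac12$. Lemma 6 and (3.7) give
$$\|M(\Lambda^2)\|_{L^1\to L^\infty}\lesssim L^{(n-1)/2}h_0(\tau).$$
By (3.2), the kernel bound holds with $h=\rho_j^{-1/2}h_0$. The two bounds on $h$ follow from $T_j\sim\alpha_0\rho_j^{1/2}$ and $\rho_j\ge1$. ∎

*Proof of Proposition 5.* Drop the sign, and consider only indices with $\rho_j\ge4$. Plancherel's theorem, (2.4) and (2.6) give
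$$\|U_jg\|_{L^2L^2}\lesssim T_j^{1/2}\|g\|.\tag{3.8}$$
Without the factor $1_{A_j}$, the formula for $U_jg$ defines a function on $\mathbb R\times\tilde A_j$ obeying the same bound. By (2.5), it solves (2.3) with $\|G(s)\|\lesssim\rho^{-1/2}\|g\|$. Lemma 4 and (2.4) therefore give
$$\|U_jg\|_{L^2L^{2^*}}\lesssim\|g\|.\tag{3.9}$$

For $l\le j-2$, (3.8) and Lemma 7 yield
$$\|U_jU_l^*\|_{L^2L^2\to L^2L^2}\lesssim(T_lT_j)^{1/2},\qquad\|U_jU_l^*\|_{L^2L^1\to L^2L^\infty}\lesssim(k_l/R_j)^{\frac{n-2}2}.$$
Interpolate, with weight $2/n$ on the second estimate:
$$\|U_jU_l^*\|_{L^2L^{2_*}\to L^2L^{2^*}}\lesssim\Big(\frac{T_lT_jk_l^2}{R_j^2}\Big)^{\frac{n-2}{2n}}\sim\Big(\frac{\rho_l}{\rho_j}\Big)^{\frac{n-2}{2n}}\le2^{-c|j-l|},$$
where $c=\kappa(n-2)/(2n)>0$. By (3.9) and duality, the bound $C2^{-c|j-l|}$ holds for all $j,l$. Hence
$$\Big\|\sum_jU_j^*F_j\Big\|_{\mathcal H}^2\lesssim\sum_{j,l}2^{-c|j-l|}\|F_j\|_{L^2L^{2_*}}\|F_l\|_{L^2L^{2_*}}\lesssim\sum_j\|F_j\|^2_{L^2L^{2_*}} .$$
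This is the dual form of the proposition. ∎

## 4. Proof of Proposition 3

Let $X=\mathcal N(u)+\|F\|_Y$, which we may assume finite. By (2.4),
$$\int(1+\rho)^{-1/2}\|G\|_{\mathcal H}\,ds+\Big(\int(1+\rho)^{-1}\|G\|^2_{\mathcal H}\,ds\Big)^{1/2}\lesssim\|F\|_Y.\tag{4.1}$$
Expand (2.3) in spherical harmonics. A *mode* is a choice of $E\in[1,2]$ and of one harmonic, with eigenvalue $\nu$. We identify square-integrable functions of the mode with elements of $\mathcal H$.

For almost every mode, the scalar coefficient $v$ solves $v''+(\Theta-\nu^2)v=G$. Hardy's inequality gives $v,v'\in L^2(-\infty,0)$.

**Step 1: the oscillatory region.** For $s\ge s_\nu$, define $g=(g_+,g_-)$ by
$$(v,v')=\sum_\pm g_\pm\,(e_\pm,e_\pm').$$
By (2.5) and (2.6),
$$|g|^2\sim\rho|v|^2+\rho^{-1}|v'|^2,\qquad g_\pm'=\pm\frac{e_\mp}{2i}(G-\varpi v).$$
In particular,
$$|g'|\lesssim\rho^{-1}|g|+\rho^{-1/2}|G|.\tag{4.2}$$
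By (2.2), $\int_{\rho\ge2}\rho^{-1}ds\lesssim1$. Gronwall's inequality shows that $g(\infty)$ exists. Applied backwards from infinity, it gives
$$\sup_{s\ge s_\nu}|g(s)|\lesssim b:=|g(\infty)|+\int_{s_\nu}^\infty\rho^{-1/2}|G|\,ds.\tag{4.3}$$
Since $\rho/r\to1$, for each mode
$$|g(\infty)|^2\lesssim\liminf_{R\to\infty}\int_{\log R}^{\log2R}\big(r|v|^2+r^{-1}|v'|^2\big)\,ds .$$
Fatou's lemma now gives $\|g(\infty)\|_{\mathcal H}\lesssim\mathcal N(u)$. By Minkowski's inequality and (4.1), $\|b\|_{\mathcal H}\lesssim X$.

Extend $g$ to $s<s_\nu$ by the constant $g(s_\nu)$. Then (4.1)–(4.3) give
$$\|g(\infty)\|_{\mathcal H}+\int_{\mathbb R}\|g'(s)\|_{\mathcal H}\,ds\lesssim X.\tag{4.4}$$

**Step 2: the almost radial part.** By (3.1), on $\mathbb R\times A_j$ we have the exact formula
$$\psi_j(\Lambda)u=\sum_\pm\Big(U_j^\pm g_\pm(\infty)-\int_{\mathbb R}1_{\{|x|<e^s\}}\,U_j^\pm g_\pm'(s)\,ds\Big).$$
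Minkowski's inequality, Proposition 5 and (4.4) give
$$\sum_j\|\psi_j(\Lambda)u\|^2_{L^2L^{2^*}(A_j)}\lesssim X^2.\tag{4.5}$$

**Step 3: the remaining part.** Fix a mode and define $s_*$ by $\rho(e^{s_*})=4\nu/\delta$. Integrals in this step are over $(-\infty,s_*)$. Put
$$\mathcal E=|v'|^2+(\Theta-\nu^2)|v|^2,\qquad J^2=\int(|v'|^2+\nu^2|v|^2)<\infty .$$
By (2.1), $\Theta'\ge2\kappa\Theta$. Also
$$\mathcal E'=\Theta'|v|^2+2\operatorname{Re}(G\bar v').$$
Both $v$ and $v'$ tend to zero along some sequence $s\to-\infty$. By (4.3), $|\mathcal E|+|vv'|\lesssim\nu b^2$ at $s_*$. Integrating $\mathcal E'$ therefore gives
$$\int\Theta|v|^2\lesssim\nu b^2+\int|G||v'|.$$
Multiplying the equation by $\bar v$ and integrating gives
$$J^2\le\int\Theta|v|^2+|vv'|(s_*)+\int|G||v|.$$
Since $\nu\ge\frac12$, these two inequalities imply $J^2\lesssim\nu b^2+\int|G|^2$. On the interval of integration $1+\rho\lesssim\nu$, so
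$$\int(1+\rho)|v|^2\lesssim\frac{J^2}\nu\lesssim b^2+\int(1+\rho)^{-1}|G|^2.\tag{4.6}$$

The operator $\psi_j(\Lambda)$ commutes with $\mathcal L$. Apply Lemma 4 to $(1-\psi_j(\Lambda))u$. By (3.1), a mode contributes on $\tilde A_j$ only if $s\le s_*$ there. The sets $\tilde A_j$ have bounded overlap. Thus (2.4), (4.6) and (4.1) give
$$\sum_j\|(1-\psi_j(\Lambda))u\|^2_{L^2L^{2^*}(A_j)}\lesssim\|b\|_{\mathcal H}^2+\|F\|_Y^2\lesssim X^2 .$$
Together with (4.5), this proves Proposition 3. ∎

## 5. Proof of Theorem 1 for $n\ge3$

We may assume $\epsilon\le\mu/2$; in case (A), put $\epsilon=\mu/2$. Let
$$w=\langle x\rangle^{-\beta},\qquad 2\beta=1+\mu/2+\epsilon\le1+\mu .$$
Write $H_0=-\Delta-Q$, $\mathcal R(z)=(H-z)^{-1}$ and $\mathcal R_0(z)=(H_0-z)^{-1}$. The potential is infinitesimally form bounded, so pairing $H\varphi$ with $w^2\varphi$ gives
$$\|w\nabla\varphi\|^2\lesssim\|w\varphi\|\|wH\varphi\|+\|w\varphi\|^2\qquad(\varphi\in D(H)).\tag{5.1}$$
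The same holds for $H_0$.

We use the following known resolvent estimates, where $z=E+i\eta$ with $E>0$ and $0<\eta\le1$.

**(R1)** In case (A), $w\mathcal R(z)w$ is uniformly bounded for $E$ in compact subsets of $(0,\infty)$. This is the form version of Mourre's theorem [ABG, §7.5]. It applies because the dilates of $H$ form a smooth family in $\mathcal B(H^1,H^{-1})$, and the commutator with the generator of dilations is $2H+(2-\mu)Z|x|^{-\mu}\ge2H$.

**(R2)** In case (B), $w\mathcal R(z)w$ and $w\mathcal R_0(z)w$ are bounded and uniformly Hölder continuous in norm for $E$ in any bounded subset of $(0,\infty)$. This is [FS, Theorem 1.1], in the version of [S, Theorem 1.2]. Condition 1.1 of [S] holds with $V_1=-Q$ and $V_2=W$, and $\beta>\frac12+\frac\mu4$.

**(R3)** In case (B), $\|w\mathcal R_0(z)w\|\lesssim E^{-1/2}$ for large $E$. This is the standard high-energy estimate for smooth long-range potentials [R].

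**(R4)** If $f$ is supported in $B(x_0,2)$, then $\|\nabla(-\Delta-z)^{-1}f\|_{L^2(B(x_0,r))}\lesssim r^{1/2}\|f\|_2$, uniformly in $z$ and $r>0$ [PV].

Since $\sigma_{\rm ess}(H)=[0,\infty)$, (R1) and (R2) show that $P_c=1_{(0,\infty)}(H)$.

**Lemma 8.** *Let $\lambda>0$, $f=1_{[\lambda^2,2\lambda^2]}(H)f$ and $u=e^{-itH}f$. Then $wu$ and $w\nabla u$ belong to $L^2L^2$. In case (B), uniformly in $\lambda$,*
$$\|w^{-1}Wu\|_{L^2L^2}\lesssim\langle\lambda\rangle^{1/2}\|f\|_2 .$$

*Proof.* We first extend (R3) to $H$. Let $\varphi=\mathcal R_0(z)wg$ with $\|g\|_2=1$ and $E$ large. By (R3) and (5.1), $\|w\varphi\|\lesssim E^{-1/2}$ and $\|w\nabla\varphi\|\lesssim1$.

Let $\chi\in C_c^\infty(B(x_m,2))$ equal $1$ on $B(x_m,1)$. Then $(-\Delta-z)(\chi\varphi)$ is bounded in $L^2$. By (R4), $\|\nabla\varphi\|_{L^2(B(x_m,2r))}\lesssim r^{1/2}$ for $r<\frac12$. Use Hardy's inequality inside the balls $B(x_m,r)$, and $|W|\lesssim r^{-1}w^2$ outside them. This gives
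$$\|w^{-1}W\varphi\|\lesssim r^{1/2}+r^{-1}E^{-1/2}.$$
Taking $r=E^{-1/3}$, we see that $\mathcal B(z):=1+w^{-1}W\mathcal R_0(z)w$ tends to the identity in norm as $E\to\infty$. The resolvent identity reads
$$\mathcal R_0(z)w=\mathcal R(z)w\,\mathcal B(z).\tag{5.2}$$
Together with (R2) and (R3), it gives $\|w\mathcal R(z)w\|\lesssim\langle E\rangle^{-1/2}$ for all $E>0$ in case (B).

Kato's smoothness theorem [RS, Theorems XIII.25 and XIII.30] converts a bound $\|w\mathcal R(z)w\|\le C_I$ for $E\in I$ into
$$\|we^{-itH}1_I(H)f\|_{L^2L^2}\lesssim C_I^{1/2}\|f\|_2.$$
Apply this to $f$ and to $Hf$, and use (5.1). This proves the first assertion in both cases. In case (B) it gives $\|wu\|_{L^2L^2}+\|w\nabla u\|_{L^2L^2}\lesssim\langle\lambda\rangle^{1/2}\|f\|_2$, and Hardy's inequality finishes the proof. ∎

For this $u$, put $u_\lambda(t,x)=\lambda^{-n/2}u(t/\lambda^2,x/\lambda)$. It solves the Schrödinger equation with potential $V_\lambda=\lambda^{-2}V(\cdot/\lambda)=-Q_\lambda+W_\lambda$. Its time frequencies lie in $[1,2]$, and its admissible norms equal those of $u$.

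**Lemma 9.** $\mathcal N(u_\lambda)\le C\|f\|_2$, *where $C$ depends only on $n$.*

*Proof.* Drop the subscript $\lambda$. Choose a smooth function $a_0$ on $[0,\infty)$ vanishing on $[0,\frac12]$, with $a_0''\ge0$ compactly supported and positive on $[\frac34,2]$. Put $a(x)=Ra_0(|x|/R)$. Then $\nabla^2a\ge0$ everywhere, $\nabla^2a\gtrsim R^{-1}$ on $R\le|x|\le2R$, and
$$|\nabla a|\lesssim1,\qquad|\Delta a|\lesssim|x|^{-1},\qquad|\Delta^2a|\lesssim|x|^{-3}.$$
For large $R$ the support of $a$ avoids the singularities, and the Morawetz identity holds:
$$\frac d{dt}\operatorname{Im}\int\bar u\,\nabla a\cdot\nabla u=2\int\nabla^2a(\nabla u,\nabla\bar u)+\int\Big(\nabla a\cdot\nabla Q-\tfrac12\Delta^2a\Big)|u|^2+\int W\operatorname{div}(|u|^2\nabla a).$$
We have $\|Hu(t)\|_2\le2\|f\|_2$, and $|V|\le1$ on $|x|>R/4$ for large $R$. Hence $\|\nabla u(t)\|_{L^2(|x|>R/2)}\le C\|f\|_2$, and the differentiated quantity is bounded by $C\|f\|_2^2$.

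The time integrals of the last two terms are at most
$$C_{V,\lambda}\iint_{|x|>R/2}w^2(|u|^2+|\nabla u|^2),$$
which tends to zero as $R\to\infty$ by Lemma 8. Thus
$$\limsup_{R\to\infty}R^{-1}\iint_{R<|x|<2R}|\nabla u|^2\le C\|f\|_2^2 .$$

Finally, let $\chi$ be a cutoff at scale $R$, equal to $1$ on $R\le|x|\le2R$ and supported in $R/2<|x|<4R$. Since $E\ge1$ on $\operatorname{supp}\hat u$,
$$\iint\chi^2|u|^2\le\operatorname{Re}\iint\chi^2\bar u\,i\partial_tu=\iint\chi^2|\nabla u|^2+\iint\big(\chi^2V-\tfrac12\Delta(\chi^2)\big)|u|^2 .$$
The last term is $o(R)$, because $R^{-1}(|V|+R^{-2})\le C_{V,\lambda}w^2$ on $\operatorname{supp}\chi$. ∎

**One dyadic energy interval.** Apply Proposition 3 to $u_\lambda$, with $Q_\lambda$ in place of $Q$ and $F=W_\lambda u_\lambda$. In case (A), $F=0$. In case (B), writing $R=2^j/\lambda$,
$$\lambda^{-2}T_j\le R\,(\lambda^2+Q(R))^{-1/2}\lesssim\langle\lambda\rangle^{-1}R\langle R\rangle^{\mu/2}.$$
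Undoing the scaling and using Lemma 8, we get
$$\|F\|_Y\lesssim\langle\lambda\rangle^{-1/2}\sum_{R\in\lambda^{-1}2^{\mathbb Z}}R^{1/2}\langle R\rangle^{\mu/4-\beta}\,\|w^{-1}Wu\|_{L^2L^2}\lesssim\|f\|_2 .$$
With Lemma 9, this proves
$$\|e^{-itH}1_{[\lambda^2,2\lambda^2]}(H)f\|_{L^2L^{2^*}}\lesssim\|f\|_2\quad\text{uniformly in }\lambda>0.\tag{5.3}$$

**Summation over energies.** We use Littlewood–Paley theory in $t$ only. If finitely many functions $u_m$ have time frequencies in $[2^m,2^{m+1}]$, then for $2\le p,q<\infty$,
$$\Big\|\sum_mu_m\Big\|_{L^qL^p}^2\lesssim\sum_m\|u_m\|_{L^qL^p}^2.\tag{5.4}$$
To see this, treat even and odd $m$ separately. Any choice of signs $u_m\mapsto\pm u_m$ is then realised by a Mikhlin multiplier in $t$, and these multipliers are uniformly bounded on $L^q(\mathbb R;L^p)$ [BCP]. Averaging over the signs, the inequalities of Khintchine and Minkowski give (5.4).

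Apply (5.4) to $u_m=e^{-itH}1_{[2^m,2^{m+1})}(H)f$. By (5.3), orthogonality and density, (1.1) holds for $(q,p)=(2,2^*)$. Interpolation with the $L^\infty L^2$ bound gives all admissible pairs.

Composing (1.1) with its dual bounds the operator $F\mapsto\int_{\mathbb R}e^{-i(t-t')H}P_cF(t')\,dt'$. The Christ–Kiselev lemma [CK] allows the truncation in (1.2) whenever $\tilde q'<q$, that is, whenever $(q,\tilde q)\ne(2,2)$. ∎

## 6. Proof of Theorem 2

We need the nonvanishing of the spectral density at zero, which in the radial case goes back to Yafaev [Y].

**Lemma 10.** *There are $\varphi\in C_c^\infty(\mathbb R^n)$ and $c,E_0>0$ such that the spectral density $\sigma_\varphi$ of $H$ satisfies $\sigma_\varphi(E)\ge c$ for $0<E<E_0$.*

*Proof.* First consider $H_0$ on radial functions, so that $\nu=(n-2)/2$. For $0\le E\le1$, let $v_E$ be the real solution of $v''+(\Theta-\nu^2)v=0$ with $e^{-\nu s}v_E\to1$ as $s\to-\infty$. Since $\Theta$ decays exponentially at $-\infty$, Volterra iteration constructs $v_E$ and shows that it depends continuously on $E$ in $C^1_{\rm loc}$.

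Because $r^2Q\gtrsim r^{2-\mu}$ at infinity, there is $s_0$ such that $\Theta\ge4\nu^2$ for all $s\ge s_0$ and $E\in[0,1]$. Define $e_\pm$ as before, with base point $s_0$. Uniformly in $E\in[0,1]$, we have $|\Pi'|\lesssim\Pi$, $\varpi=O(1)$ and $\int_{s_0}^\infty\Pi^{-1}ds\lesssim1$.

The Gronwall argument of Section 4, with $\Pi$ in place of $\rho$, now gives
$$v_E=c_Ev_E^++\overline{c_Ev_E^+},\qquad 0<|c_E|\le C,$$
where $v_E^+$ is the solution with $(g_+,g_-)\to(1,0)$ at infinity.

For $E>0$, the Volterra equation for $v_E^+/e_+$ extends continuously to energies $E+i\eta$ with $\eta\ge0$, and gives the decaying solution when $\eta>0$. The Green function of $-\partial_s^2+\nu^2-\Theta$ at $E+i0$ is therefore
$$\frac{v_E(s_<)\,v_E^+(s_>)}{-2i\,\overline{c_E}},$$
where $s_<=\min(s,s')$ and $s_>=\max(s,s')$. Its imaginary part is $v_E(s)v_E(s')/(4|c_E|^2)$. By Stone's formula, the $H_0$-spectral density of a radial $\varphi\in C_c^\infty(\mathbb R^n\setminus0)$ is a positive dimensional constant times
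$$|c_E|^{-2}\Big|\int\varphi(x)\,|x|^{-\frac{n-2}2}v_E(\log|x|)\,dx\Big|^2 .$$
Choose $\varphi$ so that the integral is nonzero at $E=0$. This proves the lemma for $H_0$, and hence in case (A).

In case (B), (5.2) gives
$$w\operatorname{Im}\mathcal R_0(z)\,w=\mathcal B(z)^*\,\big(w\operatorname{Im}\mathcal R(z)\,w\big)\,\mathcal B(z).$$
By (R2), (5.1) and Hardy's inequality, $\mathcal B(z)$ stays bounded as $z\to0$. The left side has a nonzero limit by the first part of the proof. So the nonnegative operator $w\operatorname{Im}\mathcal R(0+i0)w$, which exists by (R2), is nonzero. Its quadratic form is positive at $w^{-1}\varphi$ for some $\varphi\in C_c^\infty$. The continuity in (R2) finishes the proof. ∎

**Lower bound.** We test with a time-independent source, as in the observation of Duyckaerts and Guillarmou recorded in [HZ, §8]. Take $F(t)=\varphi$ on $[0,T]$ and pair the output with $\varphi$. Then
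$$\begin{aligned}C(T)\,T\,\|\varphi\|_{2_*}^2&\ge\Big|\operatorname{Im}\int_0^T\!\!\int_0^t\langle e^{-i(t-t')H}P_c\varphi,\varphi\rangle\,dt'\,dt\Big|\\&=\int_0^\infty\frac{TE-\sin TE}{E^2}\,\sigma_\varphi(E)\,dE .\end{aligned}$$
The integrand is nonnegative, and it is at least $cT/(2E)$ for $2/T<E<E_0$. Hence $C(T)\gtrsim\log T$ for large $T$.

**Upper bound.** First we check that $C(1)<\infty$. Split $V$ into a part that is small in $L^{n/2}$ and a bounded part. The free estimates of [KT] and Duhamel's formula then give the double-endpoint estimate for $e^{-itH}$ on $[0,1]$. Moreover, $e^{-itH}(1-P_c)$ is uniformly bounded from $H^{-1}$ to $H^1$, hence from $L^{2_*}$ to $L^{2^*}$. Subtracting gives $C(1)<\infty$.

Now let $T=2^m$ and use the Rademacher–Menshov decomposition. The set $\{0<t'<t<T\}$ is the union of the unit triangles along the diagonal and $m$ generations of dyadic squares $I\times I'$. Within one generation the intervals $I$ are disjoint, and so are the intervals $I'$. Each generation therefore defines an operator of norm $O(1)$, by the endpoint case of (1.1) and its dual. Thus $C(2^m)\le C(1)+Cm$. Since $C(T)$ is nondecreasing, the theorem follows. ∎

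## 7. Proof of Theorem 1 for $n=2$

Here we are in case (A), so $F=0$. By interpolation it suffices to treat admissible pairs with $4\le p<\infty$. We prove $\|u\|_{L^qL^p}\lesssim\mathcal N(u)$ under the hypotheses of Proposition 3.

The eigenvalues of $\Lambda$ are now $\nu\in\mathbb N_0$. For $\nu=0$, define $s_\nu$ by $\rho(e^{s_\nu})=2$. Lemmas 4, 6 and 7, the first assertion of Lemma 8, and Lemma 9 hold with the same proofs. Two steps change.

*The interpolation in Proposition 5.* Put $\theta=1-2/p$, and define $a\in[2,\infty]$ by $\theta(\frac12-\frac1a)=\frac1p$. Lemma 7 and Young's inequality give
$$\|U_jU_l^*\|_{L^{a'}L^1\to L^aL^\infty}\lesssim\|h\|_{L^{a/2}}\lesssim T_j^{-(1-2/a)}.$$
Interpolate with the $L^2L^2$ bound, with weight $\theta$ on this estimate:
$$\|U_jU_l^*\|_{L^{q'}L^{p'}\to L^qL^p}\lesssim(T_l/T_j)^{1/p}\lesssim2^{-(j-l)/p}.$$
So Proposition 5 holds with $L^qL^p$ in place of $L^2L^{2^*}$.

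*The radial mode.* Steps 1 and 2 of Section 4 apply to all modes. Step 3 applies to $\nu\ge1$, for which $v,v'\in L^2(-\infty,0)$ follows directly from the local $H^1$ bound.

Since $\psi_j(0)=1$ when $\rho_j\ge4$, it remains only to estimate the radial part $u^0$ of $u$ on the ball $\{|x|\le e^{s_*}\}$, where $\rho(e^{s_*})=8$. Note that $e^{s_*}\le8$. For $\nu=0$, the quantity $\mathcal E=|v'|^2+\Theta|v|^2$ is nondecreasing. By (4.3),
$$|v(s_*)|+\sup_{s\le s_*}|v'(s)|\lesssim b .$$
On this ball,
$$u^0(t,x)=u^0(t,e^{s_*})-\int_{-\infty}^{s_*}1_{\{|x|<e^s\}}\,\partial_s\big[u^0(t,e^s)\big]\,ds .$$
Minkowski's inequality and Bernstein's inequality in $t$ bound its $L^qL^p$ norm by
$$C\|b\|_{\mathcal H}\Big(1+\int_{-\infty}^{s_*}e^{2s/p}\,ds\Big)\lesssim\mathcal N(u).$$

The remaining contributions are summed over shells using $p,q\ge2$. Lemma 9, (5.4) and the Christ–Kiselev lemma complete the proof as in Section 5. ∎
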